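\documentclass[oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\Om{\Omega}
\def\C{\mathbb C}
\def\D{\mathbb D}
\def\eps{\varepsilon}
\def\dbar{\bar\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\avg}{avg}
\allowdisplaybreaks

\begin{document}

\title[Bergman-Toeplitz operators on pseudoconvex domains in $\C^2$]{Bergman-Toeplitz operators on pseudoconvex domains in $\C^2$: a geometric criterion for $L^p$ regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Om\subset\C^2$ be a bounded pseudoconvex domain with $C^1$ boundary. We prove that its Bergman projection is bounded on $L^p$ for some $p\ne2$ if and only if the boundary distance satisfies a Harnack inequality along analytic discs. The same condition decides whether the Bergman-Toeplitz operator $T_{K^{-\alpha}}$, $\alpha=\frac1p-\frac1q$, maps $L^p$ to $L^q$ for some $p\le q$ with $q\neq2$. No symmetry, convexity or finite type is assumed.
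\end{abstract}

\maketitle

\section{Introduction}
Let $\Om\subset\C^n$ be a bounded domain with Bergman kernel $K(\cdot,\cdot)$, Bergman projection $P$ and boundary distance $\delta$. Write $K(a):=K(a,a)$, and set
\[
T_{K^{-\alpha}}f:=P(K^{-\alpha}f),\qquad I_\Om:=\{p\in(1,\infty): P\text{ is bounded on }L^p(\Om)\}.
\]
For a class of weakly pseudoconvex domains with good kernel estimates, Khanh, Liu and Thuc \cite{KLT1} showed that $T_{K^{-\alpha}}:L^p\to L^q$, $1<p\le q<\infty$, is bounded exactly when $\alpha\ge\frac1p-\frac1q$. In \cite{KLT2} they found that on the fat Hartogs triangles $\Om_k=\{|z_1|^k<|z_2|<1\}$ this rule holds only for a restricted set of exponents. Behind both papers lies a basic question: which pseudoconvex domains have an $L^p$ theory at all?

It is known that $I_\Om=(1,\infty)$ for strongly pseudoconvex domains \cite{PS,LS}, for pseudoconvex domains of finite type in $\C^2$ \cite{McN,NRSW}, and for convex domains of finite type \cite{MS}. The interval is smaller for Hartogs triangles and their generalisations \cite{EM16,BCEM} and for worm domains with large winding \cite{KP,BS}. It can also reduce to $\{2\}$ \cite{Zey13,EM17}. These results rely on pointwise kernel estimates or on symmetry. Hedenmalm \cite{Hed} proved that $I_\Om\ne\{2\}$ for simply connected planar domains, and Zeytuncu \cite[Problems 2 and 3]{Zey20} asked what happens on general smooth pseudoconvex domains. For radial weights on the disc, the corresponding question was recently settled by Li and Wang \cite{LW}.

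We characterise the pseudoconvex domains in $\C^2$ with $C^1$ boundary for which $I_\Om\neq\{2\}$. Let $\D$ be the unit disc and $k_\Om$ the Kobayashi distance.

\begin{theorem}\label{main}
Let $\Om\subset\C^2$ be a bounded pseudoconvex domain with $C^1$ boundary. The following are equivalent, where $C$ denotes some constant depending only on $\Om$.
\begin{enumerate}[(i)]
\item $P$ is bounded on $L^p(\Om)$ for some $p\ne2$.
\item $T_{K^{-\alpha}}:L^p(\Om)\to L^q(\Om)$, with $\alpha=\frac1p-\frac1q$, is bounded for some $1<p\le q<\infty$ with $q\ne2$.
\item Every holomorphic map $f:\D\to\Om$ satisfies $\delta(f(\zeta))\le C\delta(f(0))$ for $|\zeta|\le\frac12$.
\item $|\log\delta(a)-\log\delta(b)|\le C(1+k_\Om(a,b))$ for all $a,b\in\Om$.
\item $|\nabla\log K|\le C/\delta$.
\item The form $\partial\log K$ is bounded in the Bergman metric.
\end{enumerate}
When these conditions hold, the Bergman and Kobayashi metrics are comparable. Moreover, for $q\in I_\Om$ and $1<p\le q$, the operator $T_{K^{-\alpha}}:L^p(\Om)\to L^q(\Om)$ is then bounded if and only if $\alpha\ge\frac1p-\frac1q$.
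\end{theorem}

For planar domains, $(iii)$ is the condition of Beardon and Pommerenke \cite{BP} that the boundary be uniformly perfect. Condition $(vi)$ was studied by Donnelly \cite{Don}. Some boundary regularity is needed in the theorem: the triangles $\Om_k$ satisfy $(i)$, while the discs $\zeta\mapsto(0,e^{-N(2+\zeta)})$ violate $(iii)$. The theorem does not locate the endpoints of $I_\Om$.

The proof passes through a local form of $(iii)$, called (H) below. The implications $(iv)\Rightarrow(iii)\Rightarrow$ (H) and $(i)\Rightarrow(ii)$ are immediate. In \S2, Theorems~\ref{thm1} and~\ref{thm2} derive all the assertions of Theorem~\ref{main} from (H). In \S3, Theorems~\ref{thm3} and~\ref{thm4} derive (H) from each of $(v)$, $(vi)$ and $(ii)$.

Since (H) is local, so is property $(i)$. On rigid parts of the boundary it can be read off from the Levi form.

\begin{corollary}\label{cor}
Let $\Om$ be as in Theorem~\ref{main}. Call $x\in\partial\Om$ rigid if $\Om=\{\re w>\phi(z)\}$ in some holomorphic coordinates centred at $x$. With $\mu=\Delta\phi$, consider the condition that, for some $\theta\in(0,1)$,
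\begin{equation}\label{rd}
\mu(D(z,\theta r))\le\tfrac12\,\mu(D(z,r))\quad\text{for all small }|z|\text{ and }r.
\end{equation}
\begin{enumerate}[(i)]
\item If \eqref{rd} fails at one rigid point, then $I_\Om=\{2\}$.
\item Suppose that each boundary point either is rigid and satisfies \eqref{rd}, or has a holomorphic chart in which $\Om$ is convex. Then $I_\Om$ is a neighbourhood of $2$.
\end{enumerate}
\end{corollary}

Here $D(z,r)$ is a disc in $\C$, and $B(x,r)$ will be a ball in $\C^2$. We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ for $A\lesssim B\lesssim A$. Operators are initially defined on bounded functions with compact support, and $p'$ is the exponent conjugate to $p$.

\section{Sufficient conditions}
From now on $\Om$ is as in Theorem~\ref{main}. There is $r_1>0$ such that every $x\in\partial\Om$ is the origin of unitary coordinates $(z,w)$, the \emph{coordinates at $x$}, in which
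\begin{equation}\label{coord}
\Om\cap B(x,r_1)=\{d>0\},\qquad d:=\re w-\Phi(z,\im w),\qquad |\nabla\Phi|\le\tfrac1{100}.
\end{equation}
Here $\Phi(0)=0$, $\nabla\Phi(0)=0$, and $\nabla\Phi$ has a modulus of continuity independent of $x$. Near $x$ we have $d/2\le\delta\le d$, and $\delta/d\to1$ at $x$.

A \emph{graph} is a set $\{w=h(z)\}\subset B(x,r_1/10)$ with $h$ holomorphic on a planar domain. Its \emph{slope} is $\sup|h'|$, and its \emph{depth} is $d_h(z):=d(z,h(z))$. Thus $d_{h+t}=d_h+t$ for real $t$. Two facts will be used often.
\begin{enumerate}[(A)]
\item \emph{If the boundary of a graph over a closed Jordan domain lies in $\Om$, then so does the graph.} This is the continuity principle for the family $h+t$, $0\le t\le r_1/2$.
\item \emph{If $|d_h|,|d_{\tilde h}|\le\eta$ on a domain $G$ and $E\subset G$ is compact, then}
\[
\max_E|h-\tilde h|\le C_{E,G}\big(\eta+\min_E|h-\tilde h|\big).
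\]
Indeed, $g=h-\tilde h$ satisfies $|\re g|\le2\eta+|\im g|/100$. So $g+3\eta$ has a square root with positive real part, to which the Schwarz lemma applies.
\end{enumerate}

In this section we assume the following condition.
\begin{enumerate}
\item[(H)] \emph{There are $\eps,C>0$ such that, in the coordinates at any $x\in\partial\Om$, every graph over a disc $D(z_0,R)$ which has slope at most $\eps$ and lies in $\Om\cap B(x,\eps)$ satisfies $d_h\le Cd_h(z_0)$ on $D(z_0,R/2)$.}
\end{enumerate}
We may take $\eps$ as small as we wish. For graphs of slope at most $\eps$ in $\Om\cap B(x,\eps/4)$, condition (H) has this consequence.
\begin{enumerate}
\item[(C)] \emph{The depth satisfies a two-sided Harnack inequality on compact sets. Its oscillation on $D(z,r/2)$ is at most a fixed fraction of its oscillation on $D(z,r)$.}
\end{enumerate}
The first statement follows by chaining. For the second, apply the first to $h-t$ and let $t$ increase to $\inf_{D(z,r)}d_h$.

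We next define a tangential length. A \emph{flat disc} of radius $R$ at $a$ is a set $\{w=h(z),\,|z|<R\}$, in some unitary coordinates centred at $a$, with $h$ holomorphic, $h(0)=h'(0)=0$ and $|h'|\le1$. A graph of small slope $\eps'$ over a disc of radius $R$ contains a flat disc of radius $(1-C\eps')R$ at its centre. There is a converse.
\begin{enumerate}
\item[(D)] \emph{For every $\eps'>0$ there is $r>0$ with the following property. If $|a-x|\le r$, $R\le r$ and $\delta(a)\le rR$, then a flat disc in $\Om$ of radius $R$ at $a=(z_a,w_a)$ contains a graph over $D(z_a,(1-\eps')R)$ of slope at most $\eps'$, in the coordinates at $x$.}
\end{enumerate}
To see this, let $r\to0$ and dilate by $1/R$ about $a$. Any limit disc passes through $0$ and lies in $\{\re w\ge0\}$, so it lies in $\{w=0\}$.

Fix $r_0\le\eps/100$ that works in (D) for $\eps'=\eps$, and put
\[
\ell(a):=\sup\{R\le r_0:\ \Om\text{ contains a flat disc of radius $R$ at }a\}.
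\]
Then $\ell$ is lower semicontinuous and $\ell\gtrsim\delta$. As the boundary is $C^1$, we have $\delta/\ell\to0$ when $\delta\to0$. For each $a$ choose a flat disc in $\Om$ of radius $\ell(a)/2$ at $a$, let $E_a$ be its tangent line at $a$, and set
\[
\|X\|_a:=\frac{|X|}{\ell(a)}+\frac{\dist(X,E_a)}{\delta(a)},\qquad X\in\C^2.
\]
Fix $\delta_0$ so that $\delta\le r_0\ell/2$ when $\delta\le\delta_0$. For such $a$, the chosen disc contains a graph $h_a$ over $D(z_a,\ell(a)/4)$, in the coordinates at any $x$ with $|a-x|\le r_0$.

The two theorems below are the goals of this section. In finite type, the estimates for the kernel and the metrics are due to Catlin \cite{Cat}.

\begin{theorem}\label{thm1}
Assume {\rm(H)}. Then $K\approx(\ell\delta)^{-2}$, and the Bergman and Kobayashi metrics are comparable to $\|\cdot\|$. Conditions $(iv)$, $(v)$ and $(vi)$ of Theorem~\ref{main} hold.
\end{theorem}

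\begin{theorem}\label{thm2}
Assume {\rm(H)}. Then $I_\Om$ is a neighbourhood of $2$. If $q\in I_\Om$ and $1<p\le q$, then $T_{K^{-\alpha}}:L^p\to L^q$ is bounded if and only if $\alpha\ge\frac1p-\frac1q$.
\end{theorem}

We use charts made of vertical translates of a graph of slope at most $\eps$:
\begin{equation}\label{chart}
\Psi(\zeta,\omega)=\big(z_0+R\zeta,\ h(z_0+R\zeta)+\eta\omega\big).
\end{equation}
Let $b=\Psi(\zeta,\omega)$ be close to $x$. Suppose that $R\approx\ell(b)$, that $\eta\approx\delta(b)$, and that the translate through $b$ stays in $\Om$ over a disc of radius $\approx\ell(b)$ about $z_b$. By (C), (B) and Cauchy's estimate, its tangent at $b$ makes an angle $\lesssim\delta(b)/\ell(b)$ with $E_b$. Hence
\begin{equation}\label{quasi}
\|\Psi'(\zeta,\omega)Y\|_b\approx|Y|.
\end{equation}

\begin{lemma}\label{bidisc}
For each $a\in\Om$ there is a holomorphic embedding $\Psi_a:\D^2\to\Om$ with $\Psi_a(0)=a$ and constant Jacobian of modulus $\approx\ell(a)\delta(a)$. On $Q_a:=\Psi_a(\D^2)$ we have $\delta\approx\delta(a)$, $\ell\approx\ell(a)$ and \eqref{quasi}.
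\end{lemma}

\begin{proof}
For $a$ in a compact set, take a small Euclidean bidisc. Otherwise work in the coordinates at a nearest boundary point. Take \eqref{chart} with $h=h_a$, $z_0=z_a$, $R=c\ell(a)$ and $\eta=c\delta(a)$, where $c$ is small.

By (C), the translates of $h_a$ by at most $c_1\delta(a)$ have depth $\approx\delta(a)$ over $D(z_a,\ell(a)/8)$, for a fixed $c_1>0$. So every $b\in Q_a$ satisfies $\delta(b)\approx\delta(a)$ and $\ell(b)\gtrsim\ell(a)$, with constants independent of $c$. By (B) and (C), $|h_b'-h_a'|\lesssim\delta(a)/\ell(a)$ on a disc of radius $\approx\ell(a)$ about $z_b$. Therefore $|h_b(z_a)-w_a|\lesssim c\delta(a)$. For small $c$, the point $a$ thus lies on a translate of $h_b$ by at most $c_1\delta(b)$, which gives $\ell(a)\gtrsim\ell(b)$.
\end{proof}

The main step is the construction of a plurisubharmonic function adapted to these bidiscs.

\begin{proposition}\label{psh}
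There are $c>0$ and a continuous plurisubharmonic function $v<0$ on $\Om$ such that, for every $a$, we have $v\approx v(a)$ on $Q_a$, and $v(\Psi_a(y))-c|v(a)||y|^2$ is plurisubharmonic on $\D^2$.
\end{proposition}

Given a function $u$ on $\Om$, a \emph{barrier for $u$ at $a$ with constant $C$} consists of an open set $N$ with $a\in N\Subset\Om$ and a smooth function $\beta$ near $\overline N$ with the following properties. First,
\[
\beta(a)>u(a),\qquad \beta\le u\ \text{ on }\partial N .
\]
Second, on $\overline N$,
\[
\beta\le u+C,\qquad C^{-1}\le\frac{\delta}{\delta(a)}\le C,\qquad |\partial\beta(X)|\le C\|X\|,\qquad \sum\beta_{i\bar k}X_i\bar X_k\ge C^{-1}\|X\|^2 .
\]

\begin{proof}[Proof of Proposition~\ref{psh}]
Let $u_0:=-\log(\ell\delta)$ and $u:=u_0+A|Z|^2$, where $Z$ is the position in $\C^2$. We claim that, for large $A$, every point has a barrier for $u$ with a uniform constant.

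By Lemma~\ref{key} below, there is $\ell_0>0$ such that the points with $\ell(a)\le\ell_0$ have uniform barriers for $u_0$. To these we add $A|Z|^2$.

Next let $\ell(a)>\ell_0$, with $\delta(a)$ small. Use \eqref{chart} with $h=h_a$, $z_0=z_a$, $R=\ell_0/8$, $\eta=\delta(a)$ and $|\zeta|\le1$. By (C), at points mapped into $\Om$ we have
\[
0<\delta/\delta(a)\le C_1+\re\omega+|\im\omega|/100 .
\]
Put $\beta_0:=u_0(a)+1-2\log|1+\omega/(C_1+1)|$. Since $\ell\le r_0\lesssim\ell(a)$, the function $\beta_0-u_0$ is bounded above. For a large constant $C_2$, it is at most $-1$ wherever $|\omega|=C_2$ or $\delta=\delta(a)/C_2$. Take
\[
N:=\Psi\big(\D\times D(0,C_2)\big)\cap\{\delta>\delta(a)/C_2\}\cap\Om,\qquad
\beta:=\beta_0+\frac{|\zeta|^2+|\omega|^2}{2C_2^2}+A\big(|Z|^2-|Z-a|^2\big).
\]
The last term is pluriharmonic. Where $|\zeta|=1$ we have $|Z-a|\ge\ell_0/8$, so $\beta\le u$ there if $A$ is large. By the oscillation estimate in (C), applied after raising the graph by a multiple of $\delta(a)$, the translate through any point of $\overline N$ stays in $\Om$ over a disc of radius $\approx1$. So \eqref{quasi} holds on $\overline N$, and $\beta$ is a barrier.

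The remaining points lie in a compact set. For them take $N=B(a,\delta(a)/2)$ and $\beta=u_0(a)+1+A|Z|^2-(A-1)|Z-a|^2$. This proves the claim.

We glue the barriers as in Richberg's theorem \cite{Ric}. As $u$ is upper semicontinuous, the sets $\{\beta_a>u\}\cap N_a$ form an open cover of $\Om$. Choose a subcover for which the $N_a$ are locally finite; this is possible because $\delta\approx\delta(a)$ on $N_a$. Let $\psi(b)$ be the maximum of the chosen $\beta_a(b)$ with $b\in N_a$. Near a point of $\partial N_a$, the function $\beta_a$ is smaller than another member of the family. So $\psi$ is locally a finite maximum of barriers, and $u<\psi\le u+C$.

For small $c'>0$, the Levi form of each $-e^{-c'\beta_a}$ is $\gtrsim e^{-c'\beta_a}\|X\|^2$. By Lemma~\ref{bidisc}, $v:=-e^{-c'\psi}$ has the required properties.
\end{proof}

It remains to supply the barriers at small scales.

\begin{lemma}\label{key}
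There are $\ell_0,C>0$ such that every $a$ with $\ell(a)\le\ell_0$ has a barrier for $u_0$ with constant $C$.
\end{lemma}

\begin{proof}
Otherwise there are points $a_j$ with $\ell_j:=\ell(a_j)\le1/j$ and no barrier with constant $j$. Put $\delta_j:=\delta(a_j)$, so that $\delta_j=o(\ell_j)$. Fix a non-principal ultrafilter on $\mathbb N$. Limits, the symbols $O$ and $o$, and the words ``for large $j$'' refer to it.

Let $x=\lim a_j$, and write $a_j=(z_j,w_j)$ in the coordinates at $x$. For a function $h$ of $\zeta$, put $d_j[h](\zeta):=d(z_j+\ell_j\zeta,h(\zeta))$. Since $\nabla\Phi(0)=0$,
\begin{equation}\label{lin}
d_j[h_j+g_j]=d_j[h_j]+\re g_j+o(|g_j|)\qquad\text{if }h_j,g_j\to0 .
\end{equation}

\emph{Step 1: a limit Riemann surface.} A \emph{sheet} over a bounded domain $G\subset\C$ is a sequence of holomorphic functions $h_j$ such that, locally uniformly on $G$,
\[
h_j-w_j=o(\ell_j),\qquad d_j[h_j]=O(\delta_j).
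\]
Two sheets have the same \emph{germ} at $\zeta$ if $h_j(\zeta)-\tilde h_j(\zeta)=O(\delta_j)$. By (B), this relation then holds locally uniformly on the component of their common domain containing $\zeta$. Hence the germs form a Hausdorff Riemann domain over $\C$. By (C) and (D), the graphs $h_{a_j}$ define a germ $o$ over $0$. Let $\pi:U\to\C$ be the component containing $o$. It is an open Riemann surface.

On any $U_1\Subset U$, local representatives can be glued into one sequence $h_j$, by solving a Cousin problem with data $O(\delta_j)$. The graphs of $h_j+C\delta_j$ lie in $\Om$ and have slope $o(1)$. So by (C), the limit
\[
\phi:=-\lim d_j[h_j]/\delta_j
\]
is locally uniform. If $\phi<\re g$ on a small circle, with $g$ a polynomial, then (A) applied to $h_j+\delta_jg$ gives $\phi\le\re g$ inside. Thus $\phi$ is continuous and subharmonic. By \eqref{lin}, a change of representative changes $\phi$ by a harmonic function, so $\mu:=\Delta\phi$ is a well-defined measure on $U$.

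For $y\in U_1$ and $\omega\in\C$, put
\[
\Psi_j(y,\omega):=\big(z_j+\ell_j\pi(y),\,h_j(y)+\delta_j\omega\big),\qquad t:=\re\omega-\phi(y).
\]
On compact subsets of $\{t>0\}$ and for large $j$, the map $\Psi_j$ takes values in $\Om$, and $\delta\circ\Psi_j/\delta_j\to t$. It is also injective there. Indeed, two colliding sequences would converge to distinct points of $U$ over the same point of $\C$, and these would be the same germ by (B).

\emph{Step 2: the limit of $\ell$.} Let $\rho(y)\in(0,\infty]$ be the radius of the largest schlicht disc in $U$ centred at $y$. Choose $\phi_*$ on $U$ with $\Delta\phi_*=\mu$. For $R<\rho(y)$, let $\Lambda(y,R)$ be the mean of $\phi_*-\phi_*(y)$ over the circle of radius $R$ about $y$. It is continuous, and strictly increasing in $R$ where it is positive. Put
\[
L(y,t):=\sup\{R<\rho(y):\Lambda(y,R)<t\}.
\]
We claim that $\ell\circ\Psi_j/\ell_j\to L$ locally uniformly. Let $b_j=\Psi_j(y_j,\omega_j)$, where $(y_j,\omega_j)\to(y,\omega)$.

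If $R<L$, use a representative defined near the closed disc of radius $R$ about $y$. There is a holomorphic $g$ on this disc with $g(y)=\omega$ and $\re g>\phi$. After adding constants $o(1)$ to $g$, the graphs $h_j+\delta_jg$ pass through $b_j$, lie in $\Om$ and have slope $o(1)$. So $\lim\ell(b_j)/\ell_j\ge R$.

Conversely, let $R<\lim\ell(b_j)/\ell_j$. By (D) and (C), flat discs at $b_j$ give a sheet with germ $y$ over a disc of radius larger than $R$. Its potential is nonpositive and equals $-t$ at $y$. Thus $R<\rho(y)$ and $\Lambda(y,R)\le t$, so $R\le L$. This proves the claim.

In particular $L(o,1)=1$. The function $L$ can be infinite only if $U=\C$ and $\mu=0$, so it is finite. It is continuous by the continuity of $\rho$ and the properties of $\Lambda$. Moreover, $-\log L(y,t)$ is plurisubharmonic in $(y,\omega)$. To see this, note that the Hartogs domain
\[
\Big\{(y,\omega,\xi):\ |\xi|<\rho(y),\ \ \frac1{2\pi}\int_0^{2\pi}\phi_*(y+e^{i\theta}\xi)\,d\theta<\re\omega\Big\}
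\]
is pseudoconvex and has radius $L(y,\re\omega-\phi_*(y))$. Locally $\phi-\phi_*$ is the real part of a holomorphic function, which can be absorbed into $\omega$.

\emph{Step 3: either $\mu\ne0$, or $\log\rho$ is not harmonic.} Suppose that $\mu=0$, so that $\rho=L<\infty$, and that $\log\rho$ is harmonic. The maximal schlicht disc about $o$ has a boundary point $\zeta_0$ across which it does not continue. On this disc $\rho\le|\pi-\zeta_0|$, with equality at $o$. By the maximum principle and analyticity, $\rho=|\pi-\zeta_0|$ on $U$. Translate so that $\zeta_0=0$. Then $\pi$ is a covering of $\C\setminus\{0\}$, and $s\mapsto e^s$ lifts to a map $\C\to U$. Let $H_j(s)$ be the pulled-back representatives. They exist on each compact set and are unique up to $O(\delta_j)$.

We show that (H) forces the puncture to be filled. Let
\[
\mathcal R:=\{|\re s|\le3,\ |\im s|\le2\pi\},\qquad m_j:=\max_{\mathcal R}|H_j(s+2\pi i)-H_j(s)|.
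\]
A Cousin problem gives single-valued holomorphic functions $\tilde H_j$ on $\{|\log|\zeta||<5/2\}$ with $\tilde H_j(e^s)-H_j(s)=O(m_j)$ on the corresponding part of $\mathcal R$. Split the Laurent series as $\tilde H_j=f_j+f_j^-$, where $f_j^-$ contains the negative powers, and put
\[
\eta_j:=\delta_j+m_j+\max_{|\zeta|=1}|f_j^-|=o(\ell_j).
\]
Then $f_j-w_j=o(\ell_j)$ for $|\zeta|\le e^2$, and $d_j[f_j]=O(\eta_j)$ for $1\le|\zeta|\le e^2$. By (A), the graph of $f_j+C\eta_j$ over $|\zeta|\le e^2$ lies in $\Om$. Hence by (C),
\begin{equation}\label{fill}
d_j[f_j]=O(\eta_j)\quad\text{on the whole disc }|\zeta|\le e .
\end{equation}

If $\eta_j=O(\delta_j)$, then $f_j$ is a sheet over $D(0,e)$ whose germ $y$ at $1$ belongs to $U$. This gives $\rho(y)\ge e-1>|\pi(y)|$, which is impossible. So $\delta_j=o(\eta_j)$.

By (B), the limit $G(s):=\lim(H_j(s)-f_j(e^s))/\eta_j$ exists locally uniformly for $\re s<1$. By \eqref{lin},
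\[
\re G(s)=-\lim d_j[f_j](e^s)/\eta_j .
\]
In view of \eqref{fill}, this is a bounded harmonic function of $e^s$ on the punctured disc. So $G(s)=F(e^s)$ with $F$ holomorphic on $D(0,e)$.

By (B), the functions $(H_j(s+2\pi i)-H_j(s))/\eta_j$ are locally bounded on $\C$. Their limit vanishes for $\re s<1$, so $m_j=o(\eta_j)$. Then $f_j^-/\eta_j\to F$ uniformly on $|\zeta|=1$. As $f_j^-$ has only negative powers, $F=0$. All three terms of $\eta_j$ are now $o(\eta_j)$, a contradiction.

\emph{Step 4: the barrier.} Write $-\log L=\psi_0+\psi_1$, where $\psi_1=0$ if $\mu\ne0$, while $\psi_0=0$ and $\psi_1=-\log\rho$ if $\mu=0$. By Step 3, there is a smoothly bounded connected $U_1\Subset U$ containing $o$ on which the continuous subharmonic function $S:=\phi+\psi_1$ is not harmonic. Choose the representative near $\overline{U_1}$ with $h_j(o)=w_j$, so that $\Psi_j(o,0)=a_j$.

Let $\tilde S$ be harmonic on $U_1$ and equal to $S$ on $\partial U_1$. Then $\gamma:=\tilde S(o)-S(o)>0$. On $M:=\{y\in U_1,\ t>0\}$ put
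\[
u_\infty:=-\log(Lt),\qquad\beta_0:=\psi_0+\tilde S+1-\re\omega-\eps'\log|\omega+C|,
\]
where $C$ is so large that $\re\omega+C\ge1$ on $M$. The function $\beta_0$ is continuous and plurisubharmonic, and
\[
\beta_0-u_\infty=(\tilde S-S)+(1-t+\log t)-\eps'\log|\omega+C| .
\]
For small $\eps'>0$ this exceeds $\gamma/2$ at $(o,0)$, where $t=1$. The set $N_\infty:=\{\beta_0-u_\infty>\gamma/8\}$ is relatively compact in $M$.

Mollify $\beta_0-\gamma/4$ in the local coordinates $(\pi,\omega)$ and add a small multiple of $|\pi|^2+|\omega|^2$. This gives a smooth strictly plurisubharmonic $\beta$ near $\overline{N_\infty}$, with $\beta>u_\infty$ at $(o,0)$ and $\beta<u_\infty$ on $\partial N_\infty$.

By Steps 1 and 2, $u_0\circ\Psi_j+\log(\ell_j\delta_j)\to u_\infty$ uniformly on $\overline{N_\infty}$, and \eqref{quasi} holds there uniformly for $\Psi_j$. So for large $j$, the function $\beta\circ\Psi_j^{-1}-\log(\ell_j\delta_j)$ on $\Psi_j(N_\infty)$ is a barrier at $a_j$ with constant independent of $j$. This contradicts the choice of $a_j$.
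\end{proof}

We need two classical $L^2$ estimates, in the form given in \cite{Blo}.

\begin{lemma}[H\"ormander; Donnelly-Fefferman \cite{DF}]\label{L2}
Let $\varphi$ be plurisubharmonic on a bounded pseudoconvex domain.
\begin{enumerate}[(i)]
\item If $f$ is a $\dbar$-closed $(0,1)$-form with $i\bar f\wedge f\le H\,i\partial\dbar\varphi$, then $\dbar g=f$ has a solution with $\int|g|^2e^{-\varphi}\le\int He^{-\varphi}$.
\item If $\varphi$ is smooth and strictly plurisubharmonic with $|\partial\varphi|^2_{i\partial\dbar\varphi}\le C$, then $\|g-Pg\|_2^2\le4C\int|\dbar g|^2_{i\partial\dbar\varphi}$ for all $g\in L^2$ with $\dbar g\in L^2_{\rm loc}$.
\end{enumerate}
\end{lemma}

The passage from Proposition~\ref{psh} to the invariant metrics follows Sibony \cite{Sib} and Catlin \cite{Cat}; see also Zimmer \cite{Zim}.

\begin{proof}[Proof of Theorem~\ref{thm1}]
Fix $a$. Put $v_a:=\max\{v/|v(a)|,-C_0\}$, where $C_0$ is so large that $v_a=v/|v(a)|$ on $Q_a$. Let $y=\Psi_a^{-1}$, and let $\chi(y)$ be a cutoff supported in $|y|<1$ and equal to $1$ for $|y|\le\frac12$. For a large constant $C$, the function
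\[
G:=\chi\log|y|+Cv_a
\]
is negative and plurisubharmonic on $\Om$. If $f:\D\to\Om$ is holomorphic and $f(0)=a$, then $G(f(\zeta))\le\log|\zeta|$, whence $\|f'(0)\|_a\lesssim1$. Together with Lemma~\ref{bidisc}, this gives the estimate for the Kobayashi metric.

Apply Lemma~\ref{L2} $(i)$ with weight $6G+v_a$ to $\dbar(\chi g)$, for $g=1,y_1,y_2$. We obtain holomorphic functions on $\Om$ with the same $1$-jets at $a$ as these $g$, and with squared norms $\lesssim|Q_a|$. Cauchy's estimates on $Q_a$ bound the $1$-jet of any function in $A^2(\Om)$ from above. So $K(a)\approx|Q_a|^{-1}$, the Bergman metric is comparable to $\|\cdot\|$, and $|\partial\log K(X)|\lesssim\|X\|$.

This gives $(vi)$, and also $(v)$, because $\|X\|\lesssim|X|/\delta$. Finally, $Q_a$ contains a Kobayashi ball of fixed radius about $a$, and $\delta\approx\delta(a)$ on $Q_a$. Since $k_\Om$ is a length metric, $(iv)$ follows.
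\end{proof}

For the $L^p$ bound we combine a weighted estimate in the spirit of Berndtsson and Charpentier \cite{BC} with an extrapolation argument in the spirit of Rubio de Francia \cite{RdF}.

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $b_\Om$ be the Bergman distance. We claim that there is $\kappa>0$ such that
\begin{equation}\label{weighted}
\|e^\psi Pf\|_2\le2\|e^\psi f\|_2
\end{equation}
whenever $\psi$ is real, bounded and $\kappa$-Lipschitz for $b_\Om$. Apply Lemma~\ref{L2} $(ii)$ with $\varphi=\log K$. For small $\kappa$, every $g\in e^{\pm\psi}A^2$ satisfies $\|g-Pg\|_2\le\frac1{10}\|g\|_2$. Let $g=e^\psi Pf$. The Toeplitz operator with the positive symbol $e^{-\psi}$ is invertible on $A^2$, so there is $\tilde g\in e^{-\psi}A^2$ with $P\tilde g=Pg$. Then
\[
\tfrac12\|g\|_2\|\tilde g\|_2\le|\langle g,\tilde g\rangle|=|\langle e^\psi f,\tilde g\rangle|,
\]
which proves \eqref{weighted}.

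Fix $r>0$ such that the Bergman ball $\mathcal B(a)$ of radius $r$ always lies in $Q_a$. This ball contains $\Psi_a(c\D^2)$, and it is covered by boundedly many balls of radius $r/2$. By induction, a ball of radius $n\ge1$ is covered by $C^n$ such balls. Since $\log K$ is Lipschitz, its volume is at most $C^n/K(a)$. Thus, for large $\lambda$,
\begin{equation}\label{growth}
\int_\Om e^{-\lambda b_\Om(a,b)}\,dV(a)\lesssim\frac1{K(b)} .
\end{equation}

Let $p>2$ and $s=p/(p-2)$. Let $g\ge0$ be bounded with compact support, and put
\[
g_1(b):=K(b)\int_{\mathcal B(b)}g,\qquad W(a):=\sup_b\,g_1(b)e^{-2\kappa b_\Om(a,b)} .
\]
H\"older's inequality gives
\[
W(a)^s\lesssim\int_\Om g(b)^sK(b)e^{-2\kappa s\,b_\Om(a,b)}dV(b).
\]
If $p$ is close to $2$, then $s$ is large, and \eqref{growth} gives $\|W\|_s\lesssim\|g\|_s$. Use the sub-mean value inequality, and then \eqref{weighted} with $e^{2\psi}=W+t$, $t\downarrow0$. We get
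\[
\int|Pf|^2g\lesssim\int|Pf|^2g_1\le\int|Pf|^2W\le4\int|f|^2W\lesssim\|f\|_p^2\|g\|_s .
\]
Hence $p\in I_\Om$, and $p'\in I_\Om$ by duality.

Now let $q\in I_\Om$, $1<p\le q$ and $\alpha\ge\frac1p-\frac1q$. A function $h=Pg$ satisfies $|h|\lesssim K^{1/q'}\|h\|_{q'}$, and $K$ is bounded below. Therefore
\[
\int|K^{-\alpha}h|^{p'}\lesssim\|h\|_{q'}^{p'-q'}\int|h|^{q'}K^{p'(\frac1p-\frac1q-\alpha)}\lesssim\|g\|_{q'}^{p'} .
\]
By duality, $T_{K^{-\alpha}}:L^p\to L^q$ is bounded.

Conversely, $f=K^\alpha1_{Q_a}/|Q_a|$ satisfies $T_{K^{-\alpha}}f=K(\cdot,a)$. Here $\|f\|_p\approx K(a)^{\alpha+1-1/p}$, while $\|K(\cdot,a)\|_q\gtrsim K(a)^{1-1/q}$. Since $K(a)\to\infty$ at the boundary, boundedness forces $\alpha\ge\frac1p-\frac1q$.
\end{proof}

\section{Necessary conditions}
We no longer assume (H). The idea is to look at the deepest point of a graph. Below that point the Bergman kernel can be estimated from both sides by the size of one-dimensional slices. Each of $(ii)$, $(v)$ and $(vi)$ prevents these slices from shrinking too fast, and this forces the Harnack inequality. We use the following results.

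\begin{proposition}\label{tools}
\leavevmode
\begin{enumerate}[(i)]
\item {\rm(Harrington \cite{Har})} A bounded pseudoconvex domain with Lipschitz boundary carries a plurisubharmonic function $\varrho$ with $-\varrho\approx\delta^\gamma$, for some $\gamma>0$.
\item {\rm(Ohsawa-Takegoshi \cite{OT})} Let $T\subset\{|w|<R\}$ be a bounded pseudoconvex open set in $\C^2$. Every $g_0\in A^2(T\cap\{w=0\})$ has a holomorphic extension $g$ to $T$ with $\|g\|_2\le CR\|g_0\|_2$, where $C$ is absolute.
\end{enumerate}
\end{proposition}

Let $h$ be a graph over $D(z_0,R)$ which lies in $\Om\cap B(x,r_1/100)$. The function $F(z):=-\varrho(z,h(z))\approx d_h(z)^\gamma$ is positive and superharmonic. There is $R'\in(R/2,3R/4)$ such that
\begin{equation}\label{circle}
d_h\le C_0\,d_h(z_0)\quad\text{on }|z-z_0|=R' .
\end{equation}
This follows from the Riesz decomposition of $F$, since the Green function $G$ of $\D$ satisfies
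\[
\int_{1/2}^{3/4}\max_{|z|=r}G(z,y)\,dr\lesssim G(0,y).
\]
Let $M$ be the maximum of $d_h$ on $|z-z_0|\le R'$, attained at $z_*$. To prove (H) we must show that $M\lesssim d_h(z_0)$.

Fix $\eta\in(0,\frac14)$, depending only on $\Om$, so small that
\begin{equation}\label{eta}
d_h(z')\le2\eta\,d_h(z)\quad\Longrightarrow\quad F(z')\le\tfrac12F(z).
\end{equation}
We may assume $C_0d_h(z_0)<\eta M/10$. For $\omega$ in the rectangle
\[
\mathcal Q:=\{\eta/2<\re\omega<3/4,\ |\im\omega|<\eta/20\},
\]
define
\[
a(\omega):=(z_*,h(z_*)-M\omega),\qquad S_\omega:=\{z\in D(z_0,R'):(z,h(z)-M\omega)\in\Om\},
\]
\[
\lambda(\omega):=\dist(z_*,\partial S_\omega),\qquad u:=-\log\lambda .
\]
Then $\delta(a(\omega))\approx M$, and $z_*\in S_\omega\Subset D(z_0,R')$ by \eqref{circle}. The function $u$ is bounded on $\mathcal Q$, with a bound that depends on $h$. By \eqref{coord},
\begin{equation}\label{mono}
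u(\omega')\ge u(\omega)\quad\text{if }\re(\omega'-\omega)\ge|\im(\omega'-\omega)|/100 .
\end{equation}
Similarly, when $\sigma>0$ and $\omega,\omega+2\sigma\in\mathcal Q$, the domain $\Om$ contains the bidisc
\[
Q(\omega,\sigma):=\{(z,h(z)-M\omega'):\ |z-z_*|<\lambda(\omega+2\sigma),\ |\omega'-\omega|<\sigma\}.
\]
All constants below are independent of $x$ and $h$.

\begin{lemma}\label{slice}
We have
\begin{equation}\label{twosided}
e^{2u(\omega)}\lesssim M^2K(a(\omega))\lesssim\sigma^{-2}e^{2u(\omega+2\sigma)} .
\end{equation}
\end{lemma}

\begin{proof}
The upper bound comes from $Q(\omega,\sigma)$. For the lower bound, consider the holomorphic function $\xi:=(h(z)-w)/M$ on $\Om':=\Om\cap B(x,r_1)\cap\{|z-z_0|<R'\}$. By \eqref{coord},
\[
\re\xi<d_h(z)/M+|\im\xi|/100 .
\]
Here $d_h/M\le1$ on $\Om'$, and $d_h/M<\eta/10$ near $|z-z_0|=R'$. Let $\Gamma$ be the sector $|\arg(\xi-\eta/4)|<\pi/4$. On $\{\xi\in\Gamma\}$ we thus have $|\xi|\le2$, and this set stays away from $\Om\cap\partial\Om'$.

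Define $\Theta:=(\re[(\xi-\eta/4)^2])^2$ on this set, and $\Theta:=0$ elsewhere in $\Om$. It is a uniformly bounded plurisubharmonic function on $\Om$. On the pseudoconvex set $T:=\Om'\cap\{|\xi-\omega|<\eta/20\}$ it satisfies $i\partial\dbar\Theta\gtrsim i\,d\xi\wedge d\bar\xi$.

By (A), the components of $S_\omega$ are simply connected. Koebe's theorem then gives $g_0\in A^2(S_\omega)$ with $g_0(z_*)=1$ and $\|g_0\|_2\lesssim\lambda(\omega)$. By Proposition~\ref{tools} $(ii)$, it extends to $g\in A^2(T)$ with $\|g\|_2\lesssim M\lambda(\omega)$.

Let $\chi(\xi)$ be a cutoff supported in $D(\omega,\eta/20)$ and equal to $1$ on $D(\omega,\eta/40)$. Apply Lemma~\ref{L2} $(i)$ on $\Om$ to $\dbar(\chi g)$, with the weight $C\Theta+2\chi\log|\xi-\omega|$ and $C$ large. The solution vanishes at $a(\omega)$ and has norm $\lesssim\|g\|_2$. Subtracting it from $\chi g$ gives a holomorphic function on $\Om$ with value $1$ at $a(\omega)$ and norm $\lesssim M\lambda(\omega)$.
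\end{proof}

\begin{lemma}\label{finish}
If $u(1/2)-u(\eta)\le C$, then $M\lesssim d_h(z_0)$.
\end{lemma}

\begin{proof}
Put $\lambda_1=\lambda(1/2)$ and $\lambda_2=\lambda(\eta)$, so that $\lambda_1<\lambda_2\lesssim\lambda_1$. We have $d_h\ge M/2$ on $|z-z_*|\le\lambda_1$, and $d_h=\eta M$ at some point of $|z-z_*|=\lambda_2$.

The function $m(r):=\inf_{|z-z_*|\le r}F$ is positive and concave in $\log r$ for $r\le R/4$. If $\lambda_2<R/4$, then \eqref{eta} gives $m(\lambda_2)\le m(\lambda_1)/2$, and concavity gives $R/(4\lambda_1)\le(\lambda_2/\lambda_1)^2$. So in either case $\lambda_1\gtrsim R$. Since $F\gtrsim M^\gamma$ on $D(z_*,\lambda_1)$, the mean value inequality on $D(z_0,R)$ yields $F(z_0)\gtrsim M^\gamma$.
\end{proof}

We first treat the two conditions on the diagonal of the kernel.

\begin{theorem}\label{thm3}
Each of the conditions $(v)$ and $(vi)$ of Theorem~\ref{main} implies {\rm(H)}.
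\end{theorem}

\begin{proof}
Let $E$ be the closed disc of radius $\eta/100$ about $3\eta/4$. We claim that
\[
K(a(1/2))\lesssim\max_{\omega\in E}K(a(\omega)).
\]
Under $(v)$, this holds because $\delta(a(\omega))\approx M$. Under $(vi)$, the function $-K^{-c}$ is plurisubharmonic for small $c>0$. So $K(a(\omega))^{-c}$ is positive and superharmonic on $\mathcal Q$, and the claim follows by comparison with the harmonic measure of $E$.

By \eqref{twosided} with $\sigma=\eta/20$, and by \eqref{mono}, we get $u(1/2)\le u(\eta)+C$. Now apply Lemma~\ref{finish}.
\end{proof}

The argument for the operator condition exploits the asymmetry between $q$ and $q'$. A first-order difference of $u$ turns out to be controlled by a second-order one.

\begin{theorem}\label{thm4}
Let $1<p\le q<\infty$, $q\ne2$ and $\alpha=\frac1p-\frac1q$. If $T_{K^{-\alpha}}:L^p\to L^q$ is bounded, then {\rm(H)} holds.
\end{theorem}

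\begin{proof}
Write $U(\omega):=u(\omega+2\sigma)$, and let $V(\omega)=\pi^2\sigma^2M^2e^{-2U(\omega)}$ be the volume of $Q(\omega,\sigma)$. On the concentric bidisc $Q'$ with half the radii, we have $K\lesssim1/V(\omega)$. Since $K(\cdot,a(\omega))=T_{K^{-\alpha}}(K^\alpha1_{Q'}/|Q'|)$, it follows that $\|K(\cdot,a(\omega))\|_q\lesssim V(\omega)^{-1/q'}$. Hence
\[
|K(a(\omega'),a(\omega))|\lesssim V(\omega')^{-1/q}\,V(\omega)^{-1/q'} .
\]
The left side is symmetric in $\omega$ and $\omega'$. With $c_q:=|1-2/q|>0$, we therefore obtain
\[
\log\big|M^2K(a(\omega'),a(\omega))\big|\le U(\omega)+U(\omega')-c_q|U(\omega')-U(\omega)|+2\log\tfrac1\sigma+C .
\]
Average this over the circle $|\omega'-\omega|=\tau$. The left side is subharmonic in $\omega'$, and at $\omega'=\omega$ it is at least $2u(\omega)-C$, by Lemma~\ref{slice}. Thus
\begin{equation}\label{diff}
c_q\avg|U(\omega')-U(\omega)|\le\big[\avg U(\omega')-U(\omega)\big]+2\big[U(\omega)-u(\omega)\big]+2\log\tfrac1\sigma+C .
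\end{equation}

For real $t\in(\eta/2,3/4)$ put
\[
r=r(t):=\tfrac{\eta}{100}\dist(t,\{\eta/2,3/4\}),\qquad O_n(t):=u(t+nr)-u(t-nr).
\]
Let $0<\kappa\le\frac1{10}$, and take $\tau=\kappa r$ and $\sigma=\kappa^2r$. Integrate \eqref{diff} against a smooth cutoff $\chi\ge0$ at scale $r$. We take $\chi=1$ on $\{|\re\omega-t|\le3r,\,|\im\omega|\le r\}$, with support in $\{|\re\omega-t|\le4r,\,|\im\omega|\le2r\}$.

By \eqref{mono}, all values of $u$ that occur lie between $u(t-5r)$ and $u(t+5r)$. Move the two differences in brackets onto $\chi$. This shows that the right side integrates to at most
\[
Cr^2\big(\kappa^2O_5(t)+\log\tfrac1\sigma\big).
\]
On the left, keep only the directions $|\arg(\omega'-\omega)|\le\pi/4$. For these, \eqref{mono} gives $U(\omega')\ge U(\omega+\tau/2)\ge U(\omega)$. The integral of $U(\omega+\tau/2)-U(\omega)$ over each horizontal segment of the inner rectangle telescopes, and it is at least $\frac\tau2O_1(t)$. So the left side integrates to at least $c\kappa r^2O_1(t)$. We conclude that
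\begin{equation}\label{iter}
O_1(t)\le C\kappa\,O_5(t)+\frac C\kappa\log\frac1{\kappa^2r(t)} .
\end{equation}

Let $\mathcal M:=\sup_tr(t)O_1(t)$, which is finite because $u$ is bounded. The interval $[t-5r,t+5r]$ is covered by ten intervals $[t'-r(t'),t'+r(t')]$ with $r(t')\ge r/2$. Hence $r(t)O_5(t)\le20\mathcal M$. Multiply \eqref{iter} by $r(t)$ and fix $\kappa$ small. We obtain $\mathcal M\le\frac12\mathcal M+C$. Since $[\eta,\frac12]$ is covered by boundedly many such intervals, $u(1/2)-u(\eta)\le C$. Lemma~\ref{finish} now gives (H).
\end{proof}

This completes the proof of Theorem~\ref{main}.

\begin{proof}[Proof of Corollary~\ref{cor}]
In a rigid chart, $\delta\approx\re w-\phi(z)$. Along a holomorphic graph this is a superharmonic function $F$ with $\Delta F=-\mu$.

Suppose that $I_\Om\ne\{2\}$. Take a graph over $D(z,r)$ whose real part is the least harmonic majorant of $\phi$ plus a positive constant tending to $0$. By Theorem~\ref{main} $(iv)$, the Green potential $F$ of $\mu$ on $D(z,r)$ satisfies Harnack's inequality. Its value at $z$ is at least $\frac1{2\pi}\mu(D(z,\theta r))\log\frac1\theta$. Its mean over the circle of radius $r/2$ is at most $\frac{\log 2}{2\pi}\mu(D(z,r))$. This gives \eqref{rd} for small $\theta$, and proves $(i)$.

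For $(ii)$, it suffices by compactness to check (H) near each boundary point. In a convex chart, apply Harnack's inequality to the distance from the supporting hyperplane nearest to the centre of the graph.

In a rigid chart, a small graph of small slope becomes a graph over a nearly round disc in the new $z$-plane. By chaining and scaling, we may take this disc to be $\D$. For $|z|\le\frac12$, the Riesz decomposition and \eqref{rd} give
\[
F(z)\lesssim F(0)+\int_0^{1/4}\mu(D(z,s))\frac{ds}s\lesssim F(0)+\mu(D(0,3/4))\lesssim F(0).\qedhere
\]
\end{proof}

Finally, smoothness does not make the criterion automatic. Let $\mu$ be a sum of nonzero nonnegative bumps supported in $D(2^{-j},4^{-j})$, $j\ge3$, so small that the sum is $C^\infty$. Let $\phi$ be its logarithmic potential. Let $\chi$ be a smooth convex function vanishing exactly on $(-\infty,1]$. Then $\{|w|^2e^{2\phi(z)}+\chi(|z|^2)<1\}$ is a smooth bounded pseudoconvex domain. Its boundary points over $z=0$ are rigid in the coordinates $(z,-\log w)$, and \eqref{rd} fails there.

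\end{document}
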